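\documentclass[10pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\title{Arthur parameters for the discrete spectrum over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\newtheorem*{lem*}{Lemma}
\newtheorem*{prop*}{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\theoremstyle{remark}
\newtheorem*{rems*}{Remarks}

\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\bG}{\mathbb G}
\newcommand{\bP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\sP}{\mathsf P}
\newcommand{\LG}{{}^LG}
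\newcommand{\cg}{\check{\mathfrak g}}
\newcommand{\pH}{{}^pH}
\newcommand{\pD}{{}^pD}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\CC}{\mathrm{CC}}
\newcommand{\Eu}{\mathrm{Eu}}
\newcommand{\Exc}{\mathrm{Exc}}
\newcommand{\Frob}{\mathrm{Frob}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\begin{abstract}
Let $G$ be a connected reductive group over a global function field. We attach an Arthur parameter to every discrete automorphic representation of $G$, cuspidal or residual and of any level, compatibly with the Fargues--Scholze correspondence at every place. This yields the Arthur--Ramanujan conjecture for the whole $L^2$ spectrum. The main new ingredient is that the Betti numbers of the fibers of Hecke correspondences grow polynomially in the coweight, which we deduce from the geometry of the Hitchin fibration.
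\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
Let $F$ be a global function field with constant field $\bF_q$ of characteristic $p$, and let $G$ be a connected reductive group over $F$. Fix a prime $\ell\neq p$ and an isomorphism $\Ql\cong\bC$. V.~Lafforgue \cite{Laf18} attached global $L$-parameters to cusp forms on $G$. Li-Huerta \cite{LH23} showed that their restrictions to each place agree, after semisimplification, with the local parameters $\mathrm{LLC}^{\mathrm{ss}}$ of Fargues--Scholze \cite{FS21}. These results do not say how large the Frobenius eigenvalues of the parameters can be. Arthur \cite{Art89} conjectured an answer, which applies to the entire discrete spectrum.

Write $|\cdot|$ for the character of the Weil group $W_F$ that sends a geometric Frobenius at $v$ to the order $q_v$ of the residue field. An \emph{Arthur parameter} is a homomorphism
\[
\psi:W_F\times\mathrm{SL}_2(\Ql)\to\LG
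\]
that is algebraic on $\mathrm{SL}_2$, and whose restriction to $W_F$ is a continuous, semisimple, almost everywhere unramified $L$-parameter that is pure of weight $0$. Purity means that, in every representation of $\LG$, the Frobenius eigenvalues at unramified places have complex absolute value $1$. Put
\[
\sigma_\psi(w)=\psi\big(w,\mathrm{diag}(|w|^{1/2},|w|^{-1/2})\big).
\]
Let $Z$ be the center of $G$, and fix a discrete torsion-free cocompact subgroup $\Xi$ of $Z(F)\backslash Z(\bA_F)$.

\begin{thmA}
Let $\Pi$ be an irreducible subrepresentation of $L^2(G(F)\Xi\backslash G(\bA_F))$. There is an Arthur parameter $\psi$ such that
\[
\sigma_\psi|^{\mathrm{ss}}_{W_{F_v}}=\mathrm{LLC}^{\mathrm{ss}}(\Pi_v)\quad\text{for every place }v.
\]
Moreover, every $L$-parameter that occurs in V.~Lafforgue's decomposition of the space of cusp forms is of the form $\sigma_\psi$.
\end{thmA}

There is no hypothesis on $G$, on $p$ or $q$, or on the ramification of $\Pi$.

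Theorem A controls the continuous spectrum as well. Let $O$ be a nilpotent orbit of the dual group $\widehat G$, and let $v$ be a place where $G$ is unramified. Write $A_v(O)$ for the set of $\widehat G$-conjugacy classes of elements $s\,q_v^{h/2}$ of $\widehat G\rtimes\Frob_v$, where $(e,h,f)$ is an $\mathfrak{sl}_2$-triple with $e$ in $O$, and $s$ centralizes the triple and lies in a compact subgroup. The sets $A_v(O)$ are compact and pairwise disjoint, and $A_v(0)$ consists of the tempered Satake parameters.

\begin{thmB}
There is a unique orthogonal decomposition
\[
L^2(G(F)\Xi\backslash G(\bA_F))=\bigoplus_OL^2_O
\]
into closed subrepresentations such that, for every place $v$ and every hyperspecial subgroup $K_v$ of $G(F_v)$, the spectrum of the spherical Hecke algebra on $(L^2_O)^{K_v}$ lies in $A_v(O)$.
\end{thmB}

This is the Arthur--Ramanujan conjecture in the form given by Clozel \cite{Clo07}. For everywhere unramified forms it is stated as \cite[Conjecture 3.1.7]{GLR26a}.

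\begin{rems*}\hfill
\begin{enumerate}[(1)]
\item For $\mathrm{GL}_n$, these theorems follow from work of L.~Lafforgue \cite{Laf02} and M\oe glin--Waldspurger \cite{MW89}. For other groups, Sawin--Templier \cite{ST21} and Ciubotaru--Harris \cite{CH22} proved temperedness of cusp forms under additional hypotheses. The closest results are recent, and both concern cusp forms. Gaitsgory--Lafforgue--Raskin \cite{GLR26b} treat everywhere unramified cusp forms, using the geometric Langlands equivalence. The preprints \cite{OAI26a,OAI26b} treat cusp forms of any level on split semisimple groups. What is new here is the residual and continuous spectrum, and the passage to arbitrary reductive groups. Our proof uses none of \cite{GLR26b,OAI26a,OAI26b}.
\item Theorem A constrains the residues of Eisenstein series. Suppose that $\Pi$ is a subquotient of the parabolic induction of $\tau\otimes\chi$, with $\tau$ unitary cuspidal and $\chi$ a positive real character. Then $\chi+h_\tau/2$ is conjugate to $h_\Pi/2$, where $h_\tau$ and $h_\Pi$ are the neutral elements of the two Arthur parameters. So $\chi$ lies in a finite set that depends only on the root datum. See \cite{KO22} for the unramified Borel case.
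\item Arthur also predicts that $\psi$ is elliptic; see \cite[Conjecture 12.7]{Laf18} for cusp forms. We do not prove this. It is proved for everywhere unramified cusp forms in \cite{GLR26b}. Nor do we address local Arthur packets or multiplicities.
\end{enumerate}
\end{rems*}

Theorem A rests on a geometric estimate. Let $X$ be a smooth projective connected curve over $\overline\bF_p$. Let $\mathcal G$ be a smooth affine group scheme over $X$ that is connected reductive near a nonempty finite set $x$ of points. Its sections over $X\smallsetminus x$ form an ind-affine group $\Gamma$, which maps to the affine Grassmannian at $x$.

\begin{thmC}
There is a constant $C$ such that, for all dominant $\lambda$ in the coroot lattice,
\[
\sum_i\dim H^i_c(\Gamma,\IC_\lambda)\le C(1+|\lambda|)^C.
\]
\end{thmC}

We prove a stronger statement about Hecke transforms of skyscraper sheaves; see Theorem \ref{ss:moderate}.

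Here is how Theorem C enters. A matrix coefficient of the Hecke operator $T_\lambda$ is a trace of Frobenius on cohomology of this kind, and Sawin--Templier \cite{ST21} had the idea of bounding it by Deligne's theorem. The varieties in question have dimension linear in $\lambda$, so general estimates for their Betti numbers lose an exponential factor. That factor is as large as the quantity being estimated. In \cite{ST21} it is removed by assuming base change. Theorem C removes it outright. Since the resulting bounds concern compactly supported functions, they apply to all of $L^2$ at once.

We prove Theorem C in three steps. First, we convolve with a tilting sheaf, which makes all the Hecke transforms perverse. This is modeled on the $t$-exactness theorem of F\ae rgeman--Raskin \cite{FR22}. Perversity lets us bound Betti numbers by Euler characteristics, and it shows that these can only increase when we lift to characteristic $0$ and add level structure at an auxiliary point.

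Second, we compute the Euler characteristics by characteristic cycles. The auxiliary level structure is that of \cite{FG09}, and it ensures that only elliptic Higgs fields contribute. On these, Hecke operators act by translations in the Hitchin fibers, as in \cite{DP12}. A sum of $n$ points of bounded height in an algebraic group has height polynomial in $n$, and this is the source of the polynomial bound. Third, we remove the tilting sheaf using the derived Satake equivalence.

To obtain the Arthur $\mathrm{SL}_2$, we follow the principle of Arinkin--Gaitsgory \cite{AG15} that it is measured by supports in the derived Satake category. The Chern class of the determinant bundle makes the cohomology of shtukas a module over the ring of functions on pairs $(\sigma,e)$ with $\Ad\sigma(w)e=|w|e$. Given $\sigma$, take $e$ generic among the solutions, with neutral element $h$. We show that suitable functions near $\sigma$ pair only with perverse constituents of Hecke transforms in a restricted range of degrees. With Theorem C, this bounds the real part of $\sigma$ by $h/2$. On the other hand, the real part of $\sigma$ is $h/2$ plus a vector orthogonal to $h$. So that vector vanishes.

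\subsection*{Outline}
In \S\ref{s:complexity}, we compare the complexity of a perverse sheaf with Euler characteristics. In \S\ref{s:hitchin}, we estimate iterated Hecke operators on constructible functions over $\bC$. In \S\ref{s:growth}, we deduce Theorem C. In \S\ref{s:amplitude}, we bound the perverse degrees of constituents of Hecke transforms. In \S\ref{s:shtukas}, we construct the nilpotent operator on the cohomology of shtukas. In \S\ref{s:arthur}, we prove Theorems A and B.

\subsection*{Notation}
A \emph{complex} is a complex of $\Ql$-sheaves that is bounded and constructible on quasi-compact opens. Our algebraic stacks are locally of finite type with affine diagonal. A \emph{chart} is a smooth morphism from an affine scheme. The stack of torsors under a smooth affine group scheme on a smooth projective curve is a smooth stack of this kind \cite{Hei10}. The letter $C$ denotes a constant that may change from line to line. It never depends on $\lambda$, or on the number or position of the Hecke modifications being applied.

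\section{Recollections on complexity}\label{s:complexity}
We recall Sawin's notion of complexity. We then show that, for perverse sheaves, it is controlled by an additive invariant that cannot increase under specialization.

\subsection{}\label{ss:complexity}
Let $S$ be a locally closed subvariety of $\bP^m$ over an algebraically closed field. Let $A$ be a complex on $S$, extended by zero to $\bP^m$. Write $b_j(A)$ for the total dimension of the cohomology of $A$ on the geometric generic $j$-plane, and put $c(A)=\max_jb_j(A)$. We use two results of \cite{SFFK23}.
\begin{enumerate}[a)]
\item Pullback and $!$-pushforward along a fixed morphism, and tensoring with a fixed complex, multiply $c$ by at most a constant \cite[Theorem 6.8]{SFFK23}.
\item The sum of $c$ over the simple constituents of all the $\pH^i(A)$, counted with multiplicity, is at most a constant times $c(A)$ \cite[Theorem 6.15]{SFFK23}.
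\end{enumerate}

\begin{defn*}
Let $(A_\lambda)$ be a family of complexes on an algebraic stack $Y$, indexed by a subset of a normed lattice. We call it \emph{moderate} if, for every quasi-projective $S$ and every morphism $S\to Y$, there is a constant $C$ with $c(A_\lambda|_S)\le C(1+|\lambda|)^C$.
\end{defn*}

By a), moderate families are stable under pullback, under tensoring with a fixed complex, and under $!$-pushforward along representable morphisms of finite type. It suffices to test the condition on one covering family of charts. Indeed, $S$ has a stratification whose strata have finite flat covers that lift to these charts, and a complex is a summand of the pushforward of its pullback along such a cover.

\subsection{}\label{ss:degree}
Write $\chi_j(A)$ for the Euler characteristic of $A$ on the generic $j$-plane, with $\chi_j=0$ for $j<0$. Put
\[
\deg_jA=(-1)^{m-j}\big(\chi_j(A)-2\chi_{j-1}(A)+\chi_{j-2}(A)\big),\qquad\deg A=\sum_{j=0}^m\deg_jA.
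\]

\begin{lem*}
If $A$ is perverse on $\bP^m$, then $\deg_jA\ge0$ for all $j$, and $c(A)\le C\deg A$ with $C$ depending only on $m$.
\end{lem*}
\begin{proof}
This is the argument of Beilinson's basic lemma. Let $P_j$ be the space of $j$-planes together with two distinct hyperplanes in them (both empty if $j=0$). Let $L\supset H,H'$ be the universal family. The projection $a:L\to\bP^m$ is smooth, and $H\cup H'$ has normal crossings relative to $a$. Extend the constant sheaf on $L\smallsetminus(H\cup H')$ by $!$ along $H$ and by $*$ along $H'$, and call the result $K$. By smooth base change, $a^*A\otimes K$ is obtained from $a^*A$ by the same two extensions, in either order.

Write $E_j(A)$ for the pushforward of $a^*A\otimes K[j-m]$ to $P_j$. Both $L\smallsetminus H$ and $L\smallsetminus H'$ are affine over $P_j$. So Artin vanishing shows that the generic stalk of $E_j(A)$ is concentrated in degree $0$. Now $K$ is an iterated extension of the constant sheaves on $L$, $H$, $H'$, and $H\cap H'$, placed in degrees $0$, $1$, $1$, and $2$. Hence this stalk has dimension $\deg_jA$, and $b_j\le\deg_jA+2b_{j-1}+b_{j-2}$. The lemma follows by induction on $j$.
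\end{proof}

\subsection{}\label{ss:specialization}
Let $R$ be a complete discrete valuation ring with algebraically closed residue field $k$ of characteristic $\ne\ell$, and let $\overline\eta$ be a geometric generic point of $\Spec R$. On schemes of finite type over $R$ we use the perverse $t$-structure of \cite[\S2]{Ill03}, for which $\Ql[1]$ is perverse on $\Spec R$. By Gabber's form of Artin vanishing, recalled there, $!$-pushforward along an affine morphism is left $t$-exact.

\begin{lem*}
Let $A$ be a complex on $\bP^m_R$ such that $A[1]$ lies in $\pD^{\ge0}$ and both $A_k$ and $A_{\overline\eta}$ are perverse. Then $\deg A_k\le\deg A_{\overline\eta}$.
\end{lem*}
\begin{proof}
Form $E_j(A)$ over $R$. Since $L\to P_j$ is proper, this commutes with passing to fibers. Up to shift, it is obtained from $A$ by a smooth pullback, a $*$-extension, and the $!$-pushforward along the affine morphism $L\smallsetminus H\to P_j$. Hence $E_j(A)[1+\dim P_{j,k}]$ lies in $\pD^{\ge0}$. So the costalk of $E_j(A)$ at the generic point of $P_{j,k}$ vanishes in degree $0$. The stalk there, which has dimension $\deg_jA_k$, therefore injects into the geometric generic stalk, which has dimension $\deg_jA_{\overline\eta}$.
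\end{proof}

\section{Hecke operators and the Hitchin fibration}\label{s:hitchin}
This section takes place over $\bC$. Its goal is Theorem \ref{ss:entropy}, which bounds the effect of $n$ Hecke operators on a constructible function by the product of their degrees, up to a polynomial in $n$.

\subsection{}
A constructible function $f$ on a smooth variety $U$ is uniquely a sum $\sum n_Z\Eu_Z$ of Euler obstructions of irreducible closed subvarieties. Put
\[
\CC(f)=\sum(-1)^{\dim Z}n_Z[T^*_ZU],\qquad|\CC|(f)=\sum|n_Z|[T^*_ZU].
\]
The cycle $\CC$ is compatible with smooth pullback, so it makes sense on smooth stacks. It is also compatible with external products, proper pushforward, and specialization \cite{Sab85,Ken90}. All integrals below are taken with respect to Euler characteristic.

We measure cycles on quasi-projective varieties by the degrees of their closures in fixed projective embeddings. By B\'ezout's theorem, pushforward along a fixed morphism and pullback along a fixed smooth morphism multiply degrees of effective cycles by at most a constant.

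\subsection{}\label{ss:higgs}
Let $X$ be a smooth projective connected curve. Let $X'\to X$ be a Galois cover with group $\Theta$ that is \'etale over a dense open $X^\circ$. Let $G_0$ be a pinned connected reductive group that is not a torus, with a pinned action of $\Theta$. Let $\mathcal H$ be a smooth affine group scheme over $X$, with a homomorphism $\mathcal H\to(\Res_{X'/X}G_0)^\Theta$ that is an isomorphism over $X^\circ$.

Fix a point $y$ of $X^\circ$ with local coordinate $z$, and let $I_y^+$ be the pro-unipotent radical of an Iwahori subgroup $I_y$ at $y$. Let $\chi:I_y^+\to\bG_a$ be the sum of the coordinates on the simple affine root groups of all the simple factors. Let $Y_0$ be a connected component of the stack of $\mathcal H$-torsors with a reduction to $I_y^+$ at $y$. Write $Y_1\to Y_0$ for the $\bG_a$-torsor of further reductions to $\ker\chi$.

A point of $T^*Y_1$ is a pair $(E,\varphi)$. Here $\varphi$ is a section of $\Ad(E)^\vee\otimes\omega_X$ away from $y$, whose residue pairing with $\mathrm{Lie}\,I_y^+$ is a multiple $\tau(\varphi)\,d\chi$ of $d\chi$. The function $\tau$ is the moment map for $\bG_a$. Write $M\subset T^*Y_1$ for the open substack where $\tau\ne0$. Over $X^\circ$, we identify $\Ad(E)^\vee$ with $\Ad(E)$ by an invariant form.

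\begin{lem*}\hfill
\begin{enumerate}[a)]
\item Let $(E,\varphi)$ be a point of $M$ over an algebraically closed field $K$. Over $K(\!(z)\!)$, the centralizer of $\varphi$ is a maximal torus that is anisotropic modulo the center.
\item There is a constant $B$ such that, for all $(E,\varphi)$ in $M$, the value of $\varphi$ is regular semisimple at all but at most $B$ points of $X^\circ\smallsetminus y$.
\item $M$ is an algebraic space of finite type.
\end{enumerate}
\end{lem*}
\begin{proof}
For a), work in one simple factor, with Coxeter number $\mathsf h$ and highest root $\theta$. For suitable root vectors, $\varphi$ lies in $(\tau(\sum_if_i+z^{-1}e_\theta)+\mathrm{Lie}\,I_y)\,dz/z$. Conjugating by $\rho^\vee(z^{1/\mathsf h})$ turns this into
\[
z^{-1/\mathsf h}\big(\tau(\textstyle\sum_if_i+e_\theta)+O(z^{1/\mathsf h})\big)\,dz/z.
\]
The leading term is regular semisimple, and $\rho^\vee(e^{2\pi i/\mathsf h})$ acts on its centralizer by a Coxeter element \cite{Kos59}. A Coxeter element has no nonzero invariants, which gives a).

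The torsor $E$ induces a $G_0$-torsor $E'$ on $X'$, and $\varphi$ induces a section $\varphi'$ of $\Ad(E')\otimes\mathcal L$ for a line bundle $\mathcal L$ independent of $(E,\varphi)$. The discriminant of $\varphi'$ is a nonzero section of a fixed power of $\mathcal L$, which gives b).

If some simple root had value greater than $\deg\mathcal L$ on the Harder--Narasimhan slope of $E'$, then $\varphi'$ would lie in the corresponding maximal parabolic subalgebra. This contradicts a). As $Y_0$ is connected, the $E'$ therefore form a bounded family. One recovers $E$ from a $\Theta$-equivariant structure on $E'$ and reductions on fixed infinitesimal neighborhoods of finitely many points. Hence $M$ is of finite type. Finally, $\Aut(E)$ embeds in $I_y^+$, so it is unipotent. An automorphism that fixes $\varphi$ is generically semisimple by a), so it is trivial.
\end{proof}

\subsection{}\label{ss:microlocal}
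A \emph{leg} is a pair $\xi$ consisting of a point $x$ of $X^\circ\smallsetminus y$ and a simple factor $\mathfrak g_\xi$ of $\mathrm{Lie}\,\mathcal H_x$. Legs form a finite \'etale cover of $X^\circ\smallsetminus y$. Write $\mu_\xi$ for the coroot of the highest root of $\mathfrak g_\xi$, and $o(\xi)$ for the size of its Weyl orbit. For a locally constructible function $f$ on $Y_1$, let $(T_\xi f)(E)$ be the integral of $f$ over the orbit $\Gr^{\mu_\xi}$ of modifications of $E$ at $x$ of type exactly $\mu_\xi$.

Let $M_x\subset M$ be the open subspace where $\varphi(x)$ is regular semisimple. There the centralizer of $\varphi$ on the formal disc at $x$ is a maximal torus. The modifications of $E$ at $x$ on which $\varphi$ remains regular are those given by the cocharacters of this torus. Those of type $\mu_\xi$ define a correspondence $\mathsf C_\xi$ from $M_x$ to itself. Both of its projections are finite \'etale of degree $o(\xi)$, because $\mathrm{ad}\,\varphi$ is invertible on the tangent space of $\Gr^{\mu_\xi}$ at each such modification. The correspondence preserves $\tau$ and the discriminant of $\varphi$.

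\begin{lem*}
Over $M_x$, we have $\CC(T_\xi f)=\pm\mathsf C_\xi\,\CC(f)$.
\end{lem*}
\begin{proof}
Put $\mu=\mu_\xi$. The closure $\overline\Gr{}^\mu$ is the union of $\Gr^\mu$ and the base point $*$. Near $*$, it is isomorphic to the closure of the minimal nilpotent orbit $O_{\min}\subset\mathfrak g_\xi$. The Euler obstruction of this cone at $0$ is the Euler characteristic of the complement of a generic hyperplane in $\bP(O_{\min})$. A generic hyperplane is stable under a maximal torus and contains all its fixed points, so this number is $0$; compare \cite{EM99}. Thus $\CC(1_{O_{\min}})$ is the conormal variety of $\overline O_{\min}$. Its fiber at $0$ consists of elements that commute with some element of $O_{\min}$. So this fiber contains no regular semisimple element.

Over a chart $U$ on which $E$ is trivialized near $x$, the Hecke correspondence is $U\times\overline\Gr{}^\mu$. Embed $\overline\Gr{}^\mu$ in a projective space $\bP$. Then $T_\xi f$ is the pushforward from $U\times\bP$ of the function $g$ obtained by pulling back $f$ to $U\times\Gr^\mu$ and extending by zero. So $\CC(T_\xi f)$ is the pushforward of the intersection of $\CC(g)$ with $T^*U\times\bP$. We compute this intersection over $M_x$.

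It has no points over $*$. Indeed, whether a covector lies in $\CC(g)$ depends only on its restriction to the Zariski tangent space of the Hecke correspondence. Use the other projection to write the correspondence, smooth locally, as $Y_1\times\overline\Gr{}^\mu$. Then $g=f\boxtimes1_{\Gr^\mu}$, and the covector coming from $\varphi$ has component $\pm\varphi(x)|_{\mathfrak g_\xi}$ along $\overline\Gr{}^\mu$. This is regular semisimple, so the first paragraph excludes it.

Over $\Gr^\mu$, the cycle $\CC(g)$ is the smooth pullback of $\CC(f)$. A Higgs field on the modified torsor annihilates the tangent space of $\Gr^\mu$ exactly when it is regular on $E$. So the intersection is the pullback of $\CC(f)$ to $\mathsf C_\xi$. No multiplicities arise, since $\mathsf C_\xi$ is \'etale over $M_x$.
\end{proof}

\subsection{}\label{ss:heights}
Fix a chart $U\to Y_1$. For an effective cycle on an open subspace of $M$, write $\deg_U$ for the degree of its pullback to $U\times_{Y_1}M\subset T^*U$.

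\begin{lem*}
Let $\Lambda\subset M$ be an irreducible closed subspace of dimension $D\ge1$. There is a constant $C$ with the following property. Let $\xi_1,\dotsc,\xi_n$ be legs over points $x_1,\dotsc,x_n$ such that $\Lambda$ meets $\bigcap_iM_{x_i}$. Then
\[
\deg_U(\mathsf C_{\xi_n}\dotsm\mathsf C_{\xi_1}[\Lambda])\le C(1+n)^C\prod_io(\xi_i).
\]
\end{lem*}
\begin{proof}
Choose a variety $S$ with a generically finite dominant morphism to $\Lambda$. We may shrink $S$ and enlarge its function field $K$ by a finite extension. Let $(E,\varphi)$ be the resulting Higgs bundle on $X_K$. Let $X^\varphi\subset X^\circ_K\smallsetminus y$ be the open where $\varphi$ is regular semisimple, and let $J$ be the centralizer of $\varphi$ over $X^\varphi$. We may assume that $J$ is split by a smooth projective geometrically connected Galois cover $\widetilde X\to X_K$ that is \'etale over $X^\varphi$. Let $\Sigma$ be its Galois group, and let $Q$ be the coroot lattice of $J$. Lemma \ref{ss:higgs}.a) gives $Q^\Sigma=0$.

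Choose a $\Sigma$-stable effective divisor $\mathfrak m$ on $\widetilde X$ whose support is the complement of the preimage of $X^\varphi$. If $\mathfrak m$ is large, then the norm $\Res_{\widetilde X/X}(\bG_m\otimes Q)\to J$ takes sections congruent to $1$ modulo $\mathfrak m$ to automorphisms of $E$ that preserve the level structure. Twisting $(E,\varphi)$ along this homomorphism defines a morphism $\mathrm{Pic}(\widetilde X,\mathfrak m)\otimes Q\to M_K$. Since the norm is $\Sigma$-invariant, this factors through a morphism
\[
\beta:\mathcal P=(\mathrm{Pic}(\widetilde X,\mathfrak m)\otimes Q)_\Sigma\to M_K.
\]
The groups $H_0(\Sigma,Q)$ and $H_1(\Sigma,Q)$ are finite, so $\mathcal P$ is an algebraic group of finite type over $K$.

Choose a geometric point $\widetilde x_i$ of $\widetilde X$ above each $x_i$. Then $\mathsf C_{\xi_n}\dotsm\mathsf C_{\xi_1}$ takes $(E,\varphi)$ to the image under $\beta$ of the zero-cycle formed by the $\prod_io(\xi_i)$ points
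\[
[\widetilde x_1]\otimes\alpha_1+\dotsb+[\widetilde x_n]\otimes\alpha_n,\tag{$\dagger$}
\]
where $\alpha_i$ runs through the Weyl orbit of $\mu_{\xi_i}$.

Choose a normal projective model $\overline S$ of $S$, an ample class $H$ on it, and a projective embedding of $\mathcal P$ with hyperplane class $L$. For $a$ in $\mathcal P(\overline K)$, let $Z_a$ be its closure in the product of $\overline S$ with the ambient projective space. Put
\[
\hgt(a)=1+\frac{L\cdot H^{D-1}\cdot Z_a}{H^D\cdot Z_a}.
\]
Up to normalization, this is the Weil height over the function field $K$. A morphism of quasi-projective $K$-varieties multiplies such heights by at most a constant. The $x_i$ are constant points and $\widetilde X\to X_K$ is finite, so the summands in $(\dagger)$ have bounded height. Applying the same principle to addition gives $\hgt(a+a')\le C(\hgt(a)+\hgt(a'))$. Splitting $(\dagger)$ into halves and iterating shows that it has height at most $C(1+n)^C$.

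The Khovanskii--Teissier inequality for the nef classes $L+H$ and $H$ on $Z_a$ gives
\[
(L+H)^D\cdot Z_a\le\hgt(a)^D\,(H^D\cdot Z_a).
\]
Now spread out $\mathcal P$ and $\beta$ over $S$. The closure of our zero-cycle in $\mathcal P_S$ then has degree at most $C(1+n)^C\prod_io(\xi_i)$. Its pushforward under $\beta$ is a positive multiple of the cycle in the lemma. We conclude by pulling it back to the quasi-projective scheme $\mathcal P_S\times_{Y_1}U$ and pushing it forward to $T^*U$.
\end{proof}

\subsection{}\label{ss:entropy}
Let $S\to Y_0$ be a morphism from a variety, and put $S_1=S\times_{Y_0}Y_1$.

\begin{thm*}
Let $f$ be a locally constructible function on $Y_1$. Let $\rho$ be a constructible function on $S_1$ whose integral over every fiber of $S_1\to S$ is zero. There is a constant $C$ such that, for all legs $\xi_1,\dotsc,\xi_n$,
\[
\Big|\int_{S_1}\rho\cdot T_{\xi_n}\dotsm T_{\xi_1}f\Big|\le C(1+n)^C\prod_io(\xi_i).
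\]
\end{thm*}
\begin{proof}
Stratify $S$ so that the strata lift to charts \cite[Th\'eor\`eme 6.3]{LMB00}, and push $\rho$ forward. This reduces us to the case where $S$ is a chart. Then $U=S_1=S\times\bA^1$ is a chart of $Y_1$. Put $g=T_{\xi_n}\dotsm T_{\xi_1}f$. We claim that
\[
\deg_U\big(|\CC|(g)|_M\big)\le C(1+n)^C\prod_io(\xi_i).\tag{$\ddagger$}
\]

Let $k_0\subset\bC$ be a countable algebraically closed field over which all our fixed data are defined. Suppose first that $(x_1,\dotsc,x_n)$ is a generic point of $X^n$ over $k_0$. The $x_i$ are then distinct, so the $T_{\xi_i}$ commute. For a set $I$ of indices, put $M^I=\bigcap_{i\notin I}M_{x_i}$ and $g_I=(\prod_{i\in I}T_{\xi_i})f$. By Lemma \ref{ss:higgs}.b), the $M^I$ with $\#I\le B$ cover $M$. By Lemma \ref{ss:microlocal}, over $M^I$ we have
\[
|\CC|(g)\le\Big(\prod_{i\notin I}\mathsf C_{\xi_i}\Big)|\CC|(g_I).
\]
By Lemma \ref{ss:higgs}.c), the cycle $|\CC|(g_I)$ has finitely many components on $M$, and we apply Lemma \ref{ss:heights} to each of them. The constants can be chosen uniformly, because the generic tuples of at most $B$ legs form finitely many orbits under $\Aut(\bC/k_0)$. There are at most $(1+n)^B$ sets $I$, so $(\ddagger)$ holds for generic legs.

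An arbitrary tuple of legs lies on an irreducible curve of tuples whose very general member is generic. Over the normalization of this curve, consider the iterated Hecke correspondence, formed with the closures $\overline\Gr{}^{\mu_{\xi_i}}$. One of its projections is proper. Along the other, both the correspondence and the function being integrated are locally products with the curve. So $g$ is the specialization of the corresponding functions for nearby tuples, and $\CC(g)$ is the limit of their characteristic cycles. Components contained in $\{\tau=0\}$ have their limits there, and degrees do not increase in the limit. This proves $(\ddagger)$ in general.

Now write $g|_U=\sum n_Z\Eu_Z$. If $T^*_ZU$ lies in $\{\tau=0\}$, then $Z$ and $\Eu_Z$ are $\bG_a$-invariant, so $\int\rho\,\Eu_Z=0$. By $(\ddagger)$, it remains to show that
\[
\Big|\int\rho\,\Eu_Z\Big|\le C\deg T_Z^*U
\]
with $C$ independent of $Z$. The open subsets of $U$ that admit a closed embedding into a torus form a basis of the topology that is stable under intersections. So $\rho$ is a linear combination of indicator functions of such opens $U'$. By the theorem of Franecki--Kapranov \cite{FK00}, $|\int_{U'}\Eu_Z|$ is the number of points where $T_Z^*U$ meets the graph of a generic invariant $1$-form of the torus, restricted to $U'$. B\'ezout's theorem finishes the proof.
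\end{proof}

\section{Polynomial growth}\label{s:growth}
We now prove Theorem C. After fixing notation for the Hecke action, we lift the curve and the group scheme to characteristic $0$. We apply \S\ref{s:hitchin} to a perverse modification of the Hecke transforms, and then we undo the modification.

\subsection{}\label{ss:hecke}
Put $k=\overline\bF_p$, and let $X$, $\mathcal G$, and $x$ be as in Theorem C. Write $Y$ for the stack of $\mathcal G$-torsors. Write $\mathbf G$ for the product of the adjoint groups of $\mathcal G$ at the points of $x$. Write $\Gr$ for the reduced neutral component of the affine Grassmannian of $\mathcal G$ at $x$. It is universally homeomorphic to that of $\mathbf G$.

Let $\check{\mathbf G}$ be the adjoint quotient of the dual group of $\mathbf G$. Geometric Satake attaches to each representation $V$ of $\check{\mathbf G}$ a perverse sheaf $\IC_V$ on $\Gr$, and we put $\IC_\lambda=\IC_{V_\lambda}$. Let $\mathbf U\subset\mathbf G$ be a maximal unipotent subgroup, and let $I^+\subset L^+\mathbf G$ be its preimage. Write $\Delta_\nu$ and $\nabla_\nu$ for the standard and costandard perverse sheaves of the $I^+$-orbits on $\Gr$.

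Let $\mathrm{Hck}$ be the stack of pairs $(E',E)$ of torsors with an isomorphism away from $x$ whose relative position lies in $\Gr$. Write $p'$ and $p$ for its two projections. For an $L^+\mathbf G$-equivariant complex $K$ on $\Gr$, put $K\star A=p_!(K\otimes p'^*A)$. Let $Y^\sharp\to Y$ be the $\mathbf G/\mathbf U$-bundle of reductions of the adjoint torsor at $x$ to $\mathbf U$, and put $r=\dim\mathbf G/\mathbf U$. When $K$ is regarded only as $I^+$-equivariant, the same formula gives a complex on $Y^\sharp$. In that case we include the twist $[r](r/2)$ in the definition of $K\star A$. We have $(K*K')\star A=K\star(K'\star A)$.

\begin{lem*}
The restriction of $(p',p)$ to each closed substack of bounded relative position is affine. The functor $\Delta_\nu\star-$ is left $t$-exact, and $\nabla_\nu\star-$ is right $t$-exact. In particular, tilting perverse sheaves act $t$-exactly.
\end{lem*}
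\begin{proof}
Isomorphisms away from $x$ with bounded poles are sections of an affine scheme over the curve whose coordinates have bounded poles. So they form an affine scheme over the base. For the second claim, the stratum indexed by $\nu$ is smooth over $Y$ via $p'$, and it is an affine space bundle over $Y^\sharp$ via $p$. Along $p'$, its inclusion into its closure is \'etale locally a product. Hence the two functors are the perverse pullback to this stratum, followed by $!$-pushforward and $*$-pushforward, respectively. Now apply Artin vanishing.
\end{proof}

For a $k$-point $b$ of $Y$, put $\delta_b=b_!\Ql$. The morphism $b$ is affine, so $\delta_b$ is perverse if $\Aut(b)$ is finite. By the lemma, $\IC_V\star\delta_b$ always lies in $\pD^{\ge0}$.

\subsection{}\label{ss:tilting}
\begin{lem*}
There is an $I^+$-equivariant perverse sheaf $\cT$ on $\Gr$ that surjects onto $\IC_0$ and such that $\cT*\IC_V$ is tilting for all $V$.
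\end{lem*}
\begin{proof}
These perverse sheaves form a category equivalent to the principal block of finite-dimensional modules over a quantum group at a root of unity \cite[\S9]{ABG04}. That block has enough projectives, and they are injective \cite{APW91}. Let $\cT$ be the projective cover of $\IC_0$. Convolution with $\IC_V$ is exact and has an exact two-sided adjoint. So $\cT*\IC_V$ is projective and injective, hence tilting.
\end{proof}

\subsection{}\label{ss:lifting}
The group scheme $\mathcal G$ may be wildly ramified. We can still lift it once we deepen the level.

\begin{lem*}
There exist a finite extension $R$ of $W(k)$, a smooth projective lift $\mathcal X$ of $X$ over $R$, a relative effective divisor $\mathcal D$ on $\mathcal X$ disjoint from $x$, and a smooth affine group scheme $\mathcal H$ over $\mathcal X$ that is reductive away from $\mathcal D$, such that
\begin{enumerate}[a)]
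\item there is a homomorphism $\mathcal H_k\to\mathcal G$ that is an isomorphism away from $\mathcal D_k$,
\item the geometric generic fiber of $\mathcal H$ maps to a group $(\Res G_0)^\Theta$ as in \ref{ss:higgs}, isomorphically away from $\mathcal D$,
\item on both geometric fibers, the trivial torsor has finite automorphism group.
\end{enumerate}
\end{lem*}
\begin{proof}
The generic fiber of $\mathcal G$ is quasi-split, because $k(X)$ has dimension $1$. So on an open $X^\circ\supset x$, we can identify $\mathcal G$ with $(\Res_{X'/X}G_0)^\Theta$ for a Galois cover $X'\to X$ that is \'etale over $X^\circ$. Garuti's theorem \cite{Gar96} gives $R$, $\mathcal X$, and a normal $\Theta$-cover $\mathcal X'\to\mathcal X$ whose special fiber agrees with $X'\to X$ away from the branch points. Choose $\mathcal D\ne0$ disjoint from $x$, containing $X\smallsetminus X^\circ$ and the branch locus of $\mathcal X'$. Away from $\mathcal D$, put $\mathcal H=(\Res_{\mathcal X'/\mathcal X}G_0)^\Theta$. We must extend this across $\mathcal D$.

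Let $A$ be the semilocal ring of $\mathcal X$ at the closed points of $\mathcal D$, and let $t$ be an equation for $\mathcal D$. Then $A[1/t]$ is a principal ideal domain. Let $B$ be the coordinate ring of $\mathcal H$ over $A[1/t]$, with augmentation ideal $\mathfrak a$. Choose algebra generators $u_i$ and $v_j$ of $B$ such that the $u_i$ lift a basis of $\mathfrak a/\mathfrak a^2$ and the $v_j$ lie in $\mathfrak a^2$. Then $v_j=P_j(u,v)$ for polynomials $P_j$ over $A[1/t]$ with no terms of degree less than $2$. Put $\mathsf u=t^{-n}u$, $\mathsf v=t^{-n}v$, and $B_n=A[\mathsf u,\mathsf v]\subset B$.

For large $n$, the relations give $\mathsf v_j\in tB_n$. So $(A/t^i)[\mathsf u]\to B_n/t^i$ is surjective for all $i$. It is also injective, because expansion along the identity section maps $B_n$ into $A[\![\mathsf u]\!]$. Hence $B_n$ is smooth over $A$. For $w$ in $\mathfrak a$, the coproduct of $w$ lies in $w\otimes1+1\otimes w+\mathfrak a\otimes\mathfrak a$, and its antipode lies in $-w+\mathfrak a^2$. So $B_n$ is a Hopf subalgebra for large $n$, and we use it to extend $\mathcal H$.

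Each element of $\mathfrak a$ lies in $B_n$ for large $n$, and the same holds on both geometric fibers. This gives a) and b) for large $n$. On either fiber, the groups of global sections form, as $n$ grows, a decreasing sequence of algebraic groups with trivial intersection. This gives c).
\end{proof}

\subsection{}\label{ss:perversegrowth}
Assume that $\mathbf G$ is nontrivial. Lift the points of $x$ to sections of $\mathcal X$, and choose a section $y$ of $\mathcal X\smallsetminus\mathcal D$ disjoint from them. Let $\mathcal Y$ be the $R$-stack of $\mathcal H$-torsors with a reduction to $I_y^+$, and let $b$ be its trivial point. The constructions of \ref{ss:hecke} apply to $\mathcal Y$ and to its fibers.

Bott--Samelson resolutions show that the $\Delta_\nu$ and $\nabla_\nu$ are universally locally acyclic over $R$. They also show that restriction to either geometric fiber is an equivalence on the triangulated categories that these sheaves generate. So we may regard $\cT$ as a sheaf over $R$.

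\begin{prop*}
The family $(\cT*\IC_\lambda)\star\delta_b$ on $\mathcal Y_k^\sharp$ is moderate.
\end{prop*}
\begin{proof}
Fix a chart $U\to\mathcal Y^\sharp$ and a closed embedding $U\subset\bA^m_R\subset\bP^m_R$. Write $Q_V$ for the pullback of $(\cT*\IC_V)\star\delta_b$ to $U$, extended by zero. Both of its geometric fibers are perverse, by Lemmas \ref{ss:hecke}, \ref{ss:tilting}, and \ref{ss:lifting}.c). Moreover, $Q_V[1]$ is the $!$-pushforward of a perverse sheaf along an affine morphism, so it lies in $\pD^{\ge0}$. Identify $\overline\eta$ with $\Spec\bC$. Lemma \ref{ss:specialization} gives
\[
\deg Q_{V,k}\le\deg Q_{V,\bC}.
\]

Let $Y_0$ be the component of $\mathcal Y_\bC$ containing $b$, form $Y_1$ as in \ref{ss:higgs}, and lift $b$ to a point $b_1$ of $Y_1$. The same construction on $Y_1$ gives a perverse sheaf $Q^1_V$ on $U_\bC\times\bA^1$, whose $!$-pushforward to $U_\bC$ is $Q_{V,\bC}$. For very general $t$ in $\bA^1$, the complex $Q^t_V=Q^1_V|_{U\times t}[-1]$ is perverse for all $V$. Hence Lemma \ref{ss:degree} gives
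\[
\deg Q_{V,\bC}\le\deg Q_{V,\bC}+\deg Q_V^t=\int_{U_\bC\times(\bA^1\smallsetminus t)}\rho_U\cdot\chi(Q^1_V).
\]
Here $\chi$ denotes stalkwise Euler characteristic, and $\rho_U$ is the combination of indicator functions of very general linear sections of $U_\bC$ that computes $\deg$.

Now $Q_V^1$ is obtained by applying $\cT\star-$ to $\IC_V\star\delta_{b_1}$. Let $S$ be the support of $\cT$ in the Hecke correspondence over $U_\bC$, mapped to $Y_0$ by $p'$. The last integral equals $\int_{S\times\bA^1}\rho\cdot\chi(\IC_V\star\delta_{b_1})$, where $\rho=\pm\rho_U\,\chi(\cT)\,1_{\bA^1\smallsetminus t}$. Since $\bA^1\smallsetminus t$ has Euler characteristic $0$, this $\rho$ satisfies the hypothesis of Theorem \ref{ss:entropy}.

Let $V'$ be the sum of the $V_{\mu_\xi}$ over all legs $\xi$ above $x$, and put $V_\circ=V'\oplus\mathbf 1^{\oplus\dim V'}$. The function $\chi(\IC_{\mu_\xi})$ equals $1$ on $\Gr^{\mu_\xi}$ and $\dim V_{\mu_\xi}-o(\xi)$ at the base point. So $\IC_{V_\circ}$ acts on constructible functions by $a+\sum_\xi T_\xi$, where $a\ge0$ and $a+\sum_\xi o(\xi)=\dim V_\circ$. Expanding the $n$-th power and applying Theorem \ref{ss:entropy} yields
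\[
\deg Q_{V_\circ^{\otimes n},k}\le C(1+n)^C(\dim V_\circ)^n.
\]

Put $l=1+|\lambda|$ and $n=\lceil l^3\rceil$. We estimate the multiplicity $m_\lambda$ of $V_\lambda$ in $V_\circ^{\otimes n}$ by integrating characters over the compact form of $\check{\mathbf G}$. Since $V'$ is faithful and self-dual, the normalized character of $V_\circ$ takes values in $[0,1]$. It attains $1$ only at the identity, where it has a nondegenerate maximum. For a small constant $\kappa>0$, the character of $V_\lambda$ has real part at least $1/2$ on the ball of radius $\kappa/l$. Outside this ball, the $n$-th power of the normalized character is at most $e^{-\kappa'l}$ for some constant $\kappa'>0$. On the ball of radius $n^{-1/2}$, it is bounded below by a positive constant. So for large $l$,
\[
m_\lambda/(\dim V_\circ)^n\ge C^{-1}n^{-\dim\check{\mathbf G}/2}-e^{-\kappa'l}\dim V_\lambda\ge l^{-C}.
\]
As $\deg$ is additive and nonnegative on perverse sheaves, $m_\lambda\deg Q_{V_\lambda,k}$ is at most $\deg Q_{V_\circ^{\otimes n},k}$. Hence $\deg Q_{V_\lambda,k}\le Cl^C$, and we conclude by Lemma \ref{ss:degree}.
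\end{proof}

\subsection{}\label{ss:moderate}
Theorem C follows from the next statement, by taking $b$ trivial and passing to the stalk at $b$.

\begin{thm*}
For every $k$-point $b$ of $Y$, the family $\IC_\lambda\star\delta_b$ is moderate.
\end{thm*}
\begin{proof}
We may assume that $\mathbf G$ is nontrivial. After twisting $\mathcal G$ by $b$, we may assume that $b$ is trivial. The morphism $\mathcal Y_k\to Y$ only forgets level structure away from $x$. So it is representable and of finite type, and $!$-pushforward along it commutes with $\IC_\lambda\star-$. We may therefore replace $Y$ by $\mathcal Y_k$.

Call an $L^+\mathbf G$-equivariant complex $K$ \emph{good} if the family $(K*\IC_\lambda)\star\delta_b$ is moderate. Good complexes are stable under shifts, direct summands, and convolution on the left. Let $\mathrm{Av}(\cT)$ be the $!$-average of $\cT$ from $I^+$ to $L^+\mathbf G$. It is nonzero, since $\cT$ has a nonzero map to $\IC_0$. It is good, by Proposition \ref{ss:perversegrowth} and pushforward along $Y^\sharp\to Y$.

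Let $\mathsf S$ be the symmetric algebra on $\mathrm{Lie}\,\check{\mathbf G}$ placed in degree $2$, with augmentation ideal $\mathfrak n$. By \cite[Theorem 5]{BF08}, the $L^+\mathbf G$-equivariant complexes on $\Gr$ are monoidally equivalent to perfect $\check{\mathbf G}$-equivariant dg $\mathsf S$-modules, with $\IC_V$ corresponding to $V\otimes\mathsf S$. Let $K_j$ correspond to $\mathsf S/\mathfrak n^j$. By Nakayama's lemma, $K_1*\mathrm{Av}(\cT)$ is a nonzero direct sum of shifts of complexes $\IC_V*K_1$. So $K_1$ is a summand of a shift of $\IC_{V^\vee}*K_1*\mathrm{Av}(\cT)$ for some $V$. Hence $K_1$ is good.

Fix $S\to Y$. The complex $K_j*\IC_\lambda$ is an iterated extension of at most $(1+j+|\lambda|)^C$ shifts of complexes $K_1*\IC_{\lambda'}$ with $|\lambda'|\le C(j+|\lambda|)$. So the complexity of $(K_j*\IC_\lambda)\star\delta_b$ on $S$ is polynomially bounded in $j$ and $\lambda$. The minimal free resolution of $\mathfrak n^j$ shows that the fiber of
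\[
\IC_\lambda\star\delta_b\to(K_j*\IC_\lambda)\star\delta_b
\]
is an iterated extension of complexes $\IC_V\star\delta_b[-i]$ with $i\ge2j$. Thus the fiber lies in $\pD^{\ge2j}$, and its stalks on $S$ lie in degrees at least $2j-C$. The stalks of $\IC_\lambda\star\delta_b$ lie in degrees at most $C(1+|\lambda|)$. So once $j$ is a large multiple of $1+|\lambda|$, the displayed map is injective on the cohomology of every linear section. This bounds the complexity of $\IC_\lambda\star\delta_b$ as required.
\end{proof}

\section{Cohomological amplitude}\label{s:amplitude}
Deligne's theorem turns bounds on cohomological degrees into bounds on traces. In this section we prove the bound on degrees that we need. Keep the notation of \ref{ss:hecke}, and choose a finite field over which $X$, $\mathcal G$, the points of $x$, and a fixed point $b$ of $Y$ are defined, and over which $\mathbf G$ is split.

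\subsection{}\label{ss:abg}
Let $\widetilde{\mathcal N}$ be the Springer resolution for $\check{\mathbf G}$. Let $\mathsf D$ be its bounded derived category of $\check{\mathbf G}\times\bG_m$-equivariant coherent sheaves, where linear functions on the Lie algebra have degree $2$. Write $\{1\}$ for the shift of grading. For dominant $\mu$, write $L_\mu$ for the line bundle dual to the highest weight line in $V_\mu$.

By Arkhipov--Bezrukavnikov--Ginzburg \cite[\S9]{ABG04}, there is a triangulated functor $\sP$ from $\mathsf D$ to mixed $I^+$-equivariant complexes on $\Gr$ with the following properties.
\begin{enumerate}[a)]
\item We have $\sP(\cO)=\IC_0$ and $\sP(\cF\{1\})=\sP(\cF)[1](1/2)$. Also $\sP(\cF\otimes V)=\sP(\cF)*\IC_V$, compatibly with tensor products in $V$.
\item Over $k$, we have $\Hom(\sP\cF,\sP\cF')=\bigoplus_j\Hom(\cF,\cF'\{j\}[-j])$.
\end{enumerate}
We also use Bezrukavnikov's exotic $t$-structure \cite{Bez06}; see \cite[\S\S1, 3]{Ach14} and \cite[\S4]{MR16}.
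\begin{enumerate}[a)]\setcounter{enumi}{2}
\item It is bounded, its heart has finite length, and the functors $\{1\}$ and $-\otimes V$ are exact. Up to Tate twists, $\sP$ takes its standard objects $\widehat\Delta_\nu$ to the $\Delta_\nu$, and its simple objects to shifts of tilting perverse sheaves.
\item For dominant $\mu$, the object $\widehat\Delta_{-\mu}$ is $L_\mu^{-1}$ up to a bounded shift of grading. If $s$ is a simple reflection with $s\nu<\nu$, then $\widehat\Delta_\nu$ is an extension of $\Psi_s\widehat\Delta_{s\nu}$ by $\widehat\Delta_{s\nu}\{-1\}$. Here $\Psi_s$ is a self-adjoint functor given by a correspondence over the nilpotent cone \cite[Proposition 1.5]{Ach14}.
\end{enumerate}

\subsection{}\label{ss:amplitude}
Let $Z$ be the closure of a nilpotent orbit of $\check{\mathbf G}$, and let $h$ be the dominant neutral element of that orbit. Write $\widetilde Z$ for the reduced preimage of $Z$ in $\widetilde{\mathcal N}$.

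\begin{prop*}
Let $\cF$ be an object of $\mathsf D$ with set-theoretic support in $\widetilde Z$. There is a constant $C$ such that $(\sP(\cF)*\IC_\lambda)\star\delta_b$ lies in $\pD^{\le\langle\lambda,h\rangle+C}$ for all $\lambda$.
\end{prop*}
\begin{proof}
The complex $\sP(\cF)*\IC_\lambda$ is an iterated extension of those $\nabla_\nu[-n]$ for which $\Hom(\Delta_\nu,\sP(\cF)*\IC_\lambda[n])$ is nonzero. By Lemma \ref{ss:hecke}, it suffices to show that this forces $n\le\langle\lambda,h\rangle+C$, uniformly in $\nu$. By \ref{ss:abg}.d), we may assume that $\nu=-\mu$ is antidominant, at the cost of replacing $\cF$ by finitely many other objects supported in $\widetilde Z$. By d\'evissage, we may assume that $\cF$ is a coherent sheaf on $\widetilde Z$. Coherent cohomology on $\widetilde Z$ lives in boundedly many degrees. So by \ref{ss:abg}.b), we must show for each $i$ that
\[
\big(H^i(\widetilde Z,\cF\otimes L_\mu)\otimes V_\lambda\big)^{\check{\mathbf G}}
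\]
is concentrated in $\bG_m$-degrees $j\le\langle\lambda,h\rangle+C$.

The relative spectrum of $\bigoplus_\mu L_\mu$ over the flag variety is proper over $\Spec\bigoplus_\mu V_\mu^\vee$. Hence the sum of the above spaces over $\lambda$ and $\mu$ is a finitely generated module over
\[
\Big(\cO(Z)\otimes\bigoplus_\mu V_\mu^\vee\otimes\bigoplus_\lambda V_\lambda\Big)^{\check{\mathbf G}}.
\]
So it suffices to prove that $j\le\langle\lambda,h\rangle$ for every element $a$ of this ring of degree $(j,\mu,\lambda)$ that acts nontrivially.

Regard $a$ as an invariant function of $(e,v,v')$ in $Z\times V_\mu\times V_\lambda^\vee$. It has degree $j/2$ in $e$ and is linear in $v$ and $v'$. Since $a$ acts nontrivially, it is nonzero at a triple where $v$ is a highest weight vector for a Borel subalgebra containing $e$. In particular $ev=0$. Let $h_e$ be a cocharacter attached to $e$ by the Jacobson--Morozov theorem. Invariance gives
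\[
a(e,v,v')=t^j\,a(e,h_e(t)v,h_e(t)v').
\]
The weights of $h_e$ occurring in $v$ are nonnegative, because $ev=0$. The largest weight of $h_e$ on $V_\lambda$ is the largest $n$ with $e^n\ne0$ on $V_\lambda$. As $e$ lies in $Z$, this is at most $\langle\lambda,h\rangle$. So the weights occurring in $v'$ are at least $-\langle\lambda,h\rangle$. Letting $t$ tend to $0$ gives $j\le\langle\lambda,h\rangle$.
\end{proof}

\subsection{}\label{ss:constituents}
Let $\vartheta:\mathrm{Lie}\,\check{\mathbf G}\to V$ be an equivariant polynomial map, homogeneous of degree $m$, whose zero set is $Z$. It defines a morphism $\cO\to V\otimes\cO\{2m\}$ in $\mathsf D$, and hence a morphism $\sP(\vartheta):\IC_0\to\IC_V[2m](m)$.

\begin{prop*}
There is a constant $C$ with the following property. Let $\cA$ be a nonzero pure subquotient of $\pH^i(\IC_\lambda\star\delta_b)$ such that $\pH^0(\sP(\vartheta)\star\cA)$ is the zero morphism. Then $i\le\langle\lambda,h\rangle+C$.
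\end{prop*}
\begin{proof}
Let $\mathcal K$ be the Koszul complex of $\vartheta$, which has $\wedge^nV\otimes\cO\{2mn\}$ in degree $n\ge0$. We first show that $\sP(\mathcal K)\star\cA\ne0$. Let $w$ be the weight of $\cA$. Each $\sP(\wedge^nV\otimes\cO\{2mn\})\star\cA$ is pure of weight $w$, because $p$ is proper on the support of the kernel. Suppose that $\sP(\mathcal K)\star\cA=0$. Then the fiber of $\sP(\vartheta)\star\cA$ is an iterated extension of these complexes for $n\ge2$, shifted by $[1-n]$. So the fiber has weights at most $w-1$. This makes $\pH^0(\sP(\vartheta)\star\cA)$ injective, contrary to our assumption.

The morphism $\vartheta:\mathcal K\to\mathcal K\otimes V\{2m\}$ is null-homotopic. By the exactness in \ref{ss:abg}.c), $\vartheta$ then vanishes on each of the finitely many simple exotic constituents $\cF$ of $\mathcal K$. So these are all supported in $\widetilde Z$. By the first paragraph, one of them satisfies $\sP(\cF)\star\cA\ne0$. After a fixed shift, $\sP(\cF)$ is tilting, so it acts $t$-exactly. With this shift, $\pH^i((\sP(\cF)*\IC_\lambda)\star\delta_b)$ is nonzero. Now apply Proposition \ref{ss:amplitude}.
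\end{proof}

\section{A nilpotent operator on the cohomology of shtukas}\label{s:shtukas}
We return to the group $G$ over $F$. The aim of this section is to verify the hypothesis of Proposition \ref{ss:constituents} for the sheaves that contribute near a given $L$-parameter. The link is an operator of degree $2$ that acts both on Hecke transforms and on the cohomology of shtukas.

\subsection{}\label{ss:shtukas}
From now on, $X$ denotes the curve over $\bF_q$ with function field $F$. Fix a parahoric model of $G$ over $X$ and a finite subscheme $N$ of $X$. Let $X^{\mathrm{ur}}$ be the open subset of $X\smallsetminus N$ where the model is reductive. Let $Y$ be the stack of torsors with level-$N$ structure, which is itself the stack of torsors under a smooth affine model of $G$. The groupoid $Y(\bF_q)$ is a finite disjoint union of quotients $G_\alpha(F)\backslash G(\bA_F)/K_N$, for locally trivial inner twists $G_\alpha$ of $G$ \cite[\S12]{Laf18}. Put $\cC=C_c(Y(\bF_q),\Ql)$. We use the form of $\LG$ with finite Galois quotient, and we write $\cg$ for the Lie algebra of the adjoint group of $\widehat G$.

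For a finite set $I$ and a representation $V$ of $(\LG)^I$, consider the compactly supported cohomology sheaves of the stack of shtukas with legs indexed by $I$. They are compatible with fusion \cite{Laf18}. By Xue \cite[\S6]{Xue20b}, they are ind-lisse over $(X^{\mathrm{ur}})^I$, and their stalk $H_{I,V}$ at the geometric generic point of the diagonal carries an action of $W_F^I$; see also \cite[Theorem 6.6]{LH23}. The graded vector space $H_{I,V}$ is functorial in $V|_{\widehat G^I}$, and $H_{\varnothing,\mathbf 1}=\cC$.

Let $\mathcal R$ be the ring of functions on the affine scheme of homomorphisms $W_F\to\LG$ over the Galois quotient, with $W_F$ viewed as an abstract group. The excursion algebra is $\Exc=\mathcal R^{\widehat G}$. It acts on $\cC$ and commutes with Hecke operators. Its characters correspond to conjugacy classes of semisimple $\sigma:W_F\to\LG$. We need the following theorem of Li-Huerta \cite[Theorem 6.13]{LH23}, applied to each $G_\alpha$.

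\begin{thm*}
For every place $v$, the excursion algebra of $W_{F_v}$ acts on $\cC$ through the Fargues--Scholze homomorphism to the center of the Hecke algebra at $v$.
\end{thm*}

\subsection{}\label{ss:module}
On the local Hecke stack with one leg over $X^{\mathrm{ur}}$, the relative determinant of the two adjoint lattices is a line bundle defined over $\bF_q$. Its Chern class is a morphism $\IC_{\cg}\to\IC_{\cg}[2](1)$. By rigidity, we can view it as a morphism $\IC_0\to\IC_{\mathrm{End}(\cg)}[2](1)$. Compose with the orthogonal projection $\mathrm{End}(\cg)\to\cg$ to get
\[
\varepsilon:\IC_0\to\IC_{\cg}[2](1).
\]
The Chern class acts on global cohomology by a principal nilpotent element \cite{Gin95}. So at each geometric point, $\varepsilon$ is nonzero on every simple factor of $\cg$, even after forgetting equivariance. By \ref{ss:abg}.b), the space of such morphisms is one-dimensional for each simple factor. Thus, up to a nonzero scalar on each factor, $\varepsilon$ is the image under $\sP$ of the tautological morphism $\cO\to\cg\otimes\cO\{2\}$.

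Let $\mathfrak X\subset\Spec\mathcal R\times\cg$ be the closed subscheme of pairs $(\sigma,e)$ with $\Ad\sigma(w)e=|w|e$ for all $w$ in $W_F$. Put $\mathbf M=H_{\{0\},\cO(\widehat G)}$. This is a representation of $\widehat G$, with $H_{I,V}=(\mathbf M\otimes V)^{\widehat G}$ and in particular $\cC=\mathbf M^{\widehat G}$.

\begin{lem*}
The excursion operators and $\varepsilon$ make $\mathbf M$ a $\widehat G$-equivariant $\cO(\mathfrak X)$-module.
\end{lem*}
\begin{proof}
The action of $\mathcal R$ is Drinfeld's construction \cite{LZ18}. Namely, $w$ acts through the second leg of $H_{\{0,1\},\cO(\widehat G)\boxtimes V}=\mathbf M\otimes V$. By fusion, the matrix entries of these operators commute and satisfy the relations of $\mathcal R$.

Inserting $\varepsilon$ at a new leg gives maps $H_{I,V}\to H_{I\sqcup\{*\},V\boxtimes\cg}(1)$ of degree $2$. We compute them on iterated shtukas where the new leg has its own step. There the coefficient sheaf is pulled back from a product of local Hecke stacks, and each partial Frobenius lies over the Frobenius of one factor. As $\varepsilon$ is defined over $\bF_q$, our maps of ind-lisse sheaves commute with the partial Frobenii. Hence they are $W_F^{I\sqcup\{*\}}$-equivariant, with the new factor acting trivially on the source. They are natural in $V$ and compatible with fusion in $I$. Two insertions commute, as one checks over the open set where the legs are distinct.

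In particular, we get a map $\varepsilon:\mathbf M\to\mathbf M\otimes\cg$ whose components commute with each other and with $\mathcal R$. They define an action of $\cO(\cg)$. Because of the Tate twist, equivariance in the new leg says that $w\circ\varepsilon=|w|\varepsilon$. These are the equations of $\mathfrak X$.
\end{proof}

\subsection{}\label{ss:closed}
Let $\sigma:W_F\to\LG$ be semisimple. The $e$ with $(\sigma,e)$ in $\mathfrak X$ form a vector space of nilpotent elements. Write $O(\sigma)$ for the nilpotent orbit that meets this space in a dense subset. It is stable under $\LG$.

For a nonzero nilpotent $e$ with neutral element $h$, let $N_e\subset\LG$ be the stabilizer of the line through $e$, and let $H_e$ be the centralizer of $h$ in $N_e$. Then $H_e$ is a Levi factor of $N_e$, and the projection $N_e\to H_e$ is the limit of conjugation by $h(t)$ as $t\to0$.

\begin{lem*}
Let $\mathcal I\subset\cO(\cg)$ be the ideal of $\overline{O(\sigma)}$. There exist $z$ in $\Exc$ and $n\ge1$ such that $z(\sigma)\ne0$ and $z\,\mathcal I^n=0$ in $\cO(\mathfrak X)$.
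\end{lem*}
\begin{proof}
Let $e$ be a nilpotent element outside $\overline{O(\sigma)}$. Let $\mathfrak X_e$ be the closed subscheme of those $\sigma'$ that take values in $H_e$ and satisfy $\Ad\sigma'(w)e=|w|e$. By Vinberg's theorem \cite{Vin96}, the morphisms $H_e^j/\!\!/H_e^\circ\to(\LG)^j/\!\!/\widehat G$ are finite for all $j$. So $\cO(\mathfrak X_e)^{H_e^\circ}$ is integral over $\Exc$. (A similar finiteness is used in \cite{GLR26b}.)

Suppose that the kernel of $\Exc\to\cO(\mathfrak X_e)$ vanished at $\sigma$. By lying over, some point $\sigma'$ of $\mathfrak X_e$, over an algebraically closed extension of $\Ql$, would have the same invariants as $\sigma$. Its semisimplification inside $H_e$ still lies in $\mathfrak X_e$, and is conjugate to $\sigma$. This would put $e$ in $\overline{O(\sigma)}$. So there is $z_e$ in $\Exc$ that vanishes on $\mathfrak X_e$ but not at $\sigma$.

Using the projection $N_e\to H_e$, we see that $z_e$ vanishes at every point $(\sigma',e')$ of $\mathfrak X$ with $e'$ conjugate to $e$. Let $z_0$ be the product of the $z_e$ over representatives of the finitely many orbits. Then $z_0\mathcal I$ vanishes at every point of $\mathfrak X$. It generates a finitely generated ideal, which is therefore nilpotent. Take $z$ to be a suitable power of $z_0$.
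\end{proof}

\subsection{}\label{ss:trace}
For $u$ in $\cC$ and a complex $A$ on $Y$ over $\bF_q$, put
\[
(u,A)=\sum_{a\in Y(\bF_q)}\frac{u(a)\tr(\Frob,A_a)}{\#\Aut(a)}.
\]
Let $\overline x$ be a $k$-point of $X^{\mathrm{ur}}$. The stack $\mathrm{Sht}$ of shtukas with one leg at $\overline x$ is the pullback of $(p',p):\mathrm{Hck}\to Y\times Y$ along $(\mathrm{id},\Frob)$. A morphism $\vartheta:\IC_0\to\IC_V[j]$ on the local Hecke stack at $\overline x$ induces a map $\cC\to H_c^j(\mathrm{Sht},\IC_V)$.

\begin{lem*}
Suppose that $\vartheta u=0$. Let $\cA$ be a geometrically simple pure perverse sheaf on $Y$ with $(u,\cA)\ne0$. Then $\pH^0(\vartheta\star\cA)$ is the zero morphism.
\end{lem*}
\begin{proof}
Choose a quasi-compact open $Y^\circ\subset Y$ containing the support of $u$, so large that $\vartheta u$ already vanishes in the compactly supported cohomology of the preimage $\mathrm{Sht}^\circ$ of $Y^\circ$.

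Let $K$ be an equivariant complex on $\Gr$, and let $s:K\star\cA\to\cA$ be a morphism over $Y_k^\circ$. By adjunction, $s$ gives a morphism $(p',p)_!K\to\mathbb D\cA\boxtimes\cA$ on $Y_k^\circ\times Y_k^\circ$. Restrict it to the graph of Frobenius, compose with
\[
\mathbb D\cA\otimes\Frob^*\cA\cong\mathbb D\cA\otimes\cA\to\omega_{Y^\circ},
\]
and integrate over $Y_k^\circ$. This yields a linear form $\ell_s$ on $H^0_c(\mathrm{Sht}^\circ,K)$ that is functorial in $K$. For $K=\IC_0$ and $s=\mathrm{id}$, it is given by the Lefschetz--Verdier local terms of Frobenius on $\cA$. These equal the traces on stalks \cite{GV20}, so $\ell_{\mathrm{id}}(u)=(u,\cA)$.

The complex $\IC_V\star\cA$ is pure, hence semisimple over $Y_k^\circ$ \cite{Sun12}. Suppose that $\pH^0(\vartheta\star\cA)\ne0$. Since $\cA$ is geometrically simple, $\vartheta\star\cA$ then has a left inverse $s$ over $Y_k^\circ$. So $(u,\cA)=\ell_{\mathrm{id}}(u)=\ell_s(\vartheta u)=0$, a contradiction.
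\end{proof}

\section{Arthur parameters}\label{s:arthur}
We combine the previous three sections into an estimate for Hecke operators, and we deduce Theorems A and B from it. Keep the notation of \S\ref{s:shtukas}.

\subsection{}\label{ss:estimate}
Let $x$ be a closed point of $X^{\mathrm{ur}}$ at which $G$ splits, and let $d$ be its degree. For a dominant weight $\lambda$ of the adjoint group of $\widehat G$, write $T_\lambda$ for the spherical Hecke operator at $x$ whose Satake transform is the character $\chi_\lambda$ of $V_\lambda$.

\begin{prop*}
Let $O$ be a nilpotent orbit stable under $\LG$, with dominant neutral element $h$. Let $u$ be an element of $\cC$ that is killed in $\mathbf M$ by a power $\mathcal I^n$ of the ideal of $\overline O$. For every $u'$ in $\cC$, there is a constant $C$ such that the $L^2$ inner product satisfies
\[
|\langle u,T_\lambda u'\rangle|\le C(1+|\lambda|)^C\,q_x^{\langle\lambda,h\rangle/2}.
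\]
\end{prop*}
\begin{proof}
We may assume that $u'$ is supported at one point $b$. Apply \ref{ss:hecke} to the $d$ geometric points above $x$, and put $A_\lambda=\IC_{(\lambda,\dotsc,\lambda)}\star\delta_b$. This complex is defined over $\bF_q$ and has weights at most $0$. Up to a fixed scalar, $\langle u,T_\lambda u'\rangle$ equals $(u,A_\lambda)$. (Depending on conventions, $V_\lambda$ should be dualized here. This changes nothing, since $-w_0h=h$.) Now $(u,A_\lambda)$ is the sum of the numbers $(-1)^i(u,\cA)$, where $\cA$ runs over the simple constituents of the $\pH^i(A_\lambda)$ that are nonzero on a fixed quasi-compact open containing the support of $u$. Each $\cA$ is pure of weight at most $i$.

Suppose that $(u,\cA)\ne0$. A simple perverse sheaf with nonzero trace function is geometrically simple. Let $V$ be the dual of the degree-$m$ part of $\mathcal I^n$, with $m$ so large that the tautological polynomial map $\cg\to V$ has zero set $\overline O$. Compose the $m$-th convolution power of $\varepsilon$ with the projection $\cg^{\otimes m}\to V$. This gives a morphism $\vartheta:\IC_0\to\IC_V[2m](m)$ over $X^{\mathrm{ur}}$. By assumption, $\vartheta u=0$ in $H_{\{0\},V}$. Since the cohomology sheaves are ind-lisse, $\vartheta u$ also vanishes at each geometric point above $x$. Lemma \ref{ss:trace} shows that $\pH^0(\vartheta\star\cA)=0$ at each of these $d$ points.

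By \ref{ss:module}, $\vartheta$ agrees with the image under $\sP$ of the tautological map, up to an automorphism of $V$. Here we use that $\mathcal I$ is stable under scaling each simple factor. So Proposition \ref{ss:constituents} applies, with $Z=\overline O{}^d$ and the direct sum of the $d$ tautological maps. It gives $i\le d\langle\lambda,h\rangle+C$.

The Frobenius eigenvalues on the stalks of $\cA$ along the support of $u$ therefore have absolute value at most $Cq_x^{\langle\lambda,h\rangle/2}$. By Theorem \ref{ss:moderate} and \ref{ss:complexity}, the dimensions of these stalks, summed over all $\cA$, total at most $C(1+|\lambda|)^C$.
\end{proof}

\subsection{}\label{ss:main}
For $u$ in $\cC$, write $\overline u$ for the sum of its $\Xi$-translates. Let $f$ be a nonzero element of $L^2(Y(\bF_q)/\Xi)$ that is an eigenvector for the spherical Hecke algebra of $G(F_x)$. Say that a semisimple $\sigma:W_F\to\LG$ \emph{belongs to} $f$ if there is $u_0$ in $\cC$ with $\langle\overline u_0,f\rangle\ne0$ and
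\[
\langle\overline{zu_0},f\rangle=z(\sigma)\langle\overline u_0,f\rangle\quad\text{for all }z\text{ in }\Exc.
\]

\begin{thm*}
At least one $\sigma$ belongs to $f$. Every $\sigma$ that belongs to $f$ equals $\sigma_\psi$ for an Arthur parameter $\psi$ that is unramified on $X^{\mathrm{ur}}$.
\end{thm*}
\begin{proof}
Let $\cC_f$ be the quotient of $\cC$ by the space of $u$ with $\langle\overline{zu},f\rangle=0$ for all $z$. It is a nonzero $\Exc$-module. It is a quotient of $\cC/\mathfrak m\cC$ for a maximal ideal $\mathfrak m$ of the Hecke algebra at $x$, so it is finite-dimensional \cite[\S5]{BJ79}. Any eigenvector in $\cC_f$ provides a $\sigma$ that belongs to $f$. Conversely, any such $\sigma$ occurs in $\cC/\mathfrak m\cC$. The ind-lisseness in \ref{ss:shtukas} and the argument of \cite[Proposition 11.7]{Laf18} then show that $\sigma$ is continuous and unramified on $X^{\mathrm{ur}}$; see \cite[\S3]{Xue20a}. By Theorem \ref{ss:shtukas}, the semisimple part $s$ of $\sigma(\Frob_x)$ is the Satake parameter of $f$.

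Choose $e$ in $O(\sigma)$ with $(\sigma,e)$ in $\mathfrak X$. If $e\ne0$, then the Zariski closure of the image of $\sigma$ is a reductive subgroup of $N_e$. So it lies in $H_e$ for a suitable choice of neutral element $h$. If $e=0$, put $h=0$. In both cases,
\[
\sigma_0(w)=\sigma(w)\,|w|^{-h/2}
\]
is a continuous semisimple $L$-parameter that centralizes the $\mathfrak{sl}_2$-triple. This defines a homomorphism $\psi$ with $\sigma=\sigma_\psi$. It remains to prove that $\sigma_0$ is pure of weight $0$. After conjugating, we may assume that $h$ is dominant.

Take $z$ as in Lemma \ref{ss:closed}, and put $u=zu_0$. Then $\langle\overline u,f\rangle\ne0$, and $u$ satisfies the hypothesis of Proposition \ref{ss:estimate} for $O=O(\sigma)$. We have $\langle\overline u,T_\lambda\overline u\rangle=\sum_{\zeta\in\Xi}\langle u,T_\lambda\zeta u\rangle$. The $T_\lambda$ preserve the degrees attached to rational characters of $G$, so only a fixed finite set of $\zeta$ contributes. Hence
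\[
|\langle\overline u,T_\lambda\overline u\rangle|\le C(1+|\lambda|)^Cq_x^{\langle\lambda,h\rangle/2}.
\]
Apply this to the irreducible summands of $(V_\lambda\otimes V_\lambda^\vee)^{\otimes n}$. We obtain
\[
|\chi_\lambda(s)|^{2n}\frac{|\langle\overline u,f\rangle|^2}{\|f\|^2}\le\|T_\lambda^n\overline u\|^2\le C(1+n|\lambda|)^C(\dim V_\lambda)^{2n}q_x^{n\langle\lambda,h\rangle}.
\]
Letting $n$ tend to infinity gives $|\chi_\lambda(s)|\le(\dim V_\lambda)\,q_x^{\langle\lambda,h\rangle/2}$ for all $\lambda$.

By the Weyl character formula, the sum of the Weyl conjugates of the weight $n\lambda$ is a signed sum of boundedly many characters $\chi_\mu$ with $\mu\le n\lambda$. So the $n$-th power sum of the numbers $(w\lambda)(s)$, for $w$ in the Weyl group, is at most a polynomial in $n$ times $q_x^{n\langle\lambda,h\rangle/2}$. Each of these numbers therefore has absolute value at most $q_x^{\langle\lambda,h\rangle/2}$. Write the hyperbolic part of $s$ in the adjoint group as $q_x^\nu$, and let $\nu^+$ be the dominant conjugate of $\nu$. We have shown that $\langle\lambda,\nu^+\rangle\le\langle\lambda,h/2\rangle$ for all dominant $\lambda$. For the Killing form, this gives $(\nu^+,\nu^+)\le(\nu^+,h/2)$, so
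\[
\|\nu\|\le\|h/2\|.
\]

On the other hand, $\nu=\nu_0+h/2$, where $q_x^{\nu_0}$ is the hyperbolic part of $\sigma_0(\Frob_x)$. The element $\nu_0$ centralizes the triple, so it is orthogonal to $h$. Thus $\|\nu\|^2=\|\nu_0\|^2+\|h/2\|^2$, and $\nu_0=0$.

The center of $G(F_x)$ acts unitarily on $f$. So the image of $\sigma_0(\Frob_x)$ in the abelianization of $\widehat G$ is compact as well. Hence $\sigma_0(\Frob_x)$ has eigenvalues of absolute value $1$ in every representation of $\LG$. By L.~Lafforgue \cite[Th\'eor\`eme VII.6]{Laf02}, every irreducible lisse Weil sheaf on $X^{\mathrm{ur}}$ is pure of some real weight. This weight can be read off at $x$, so $\sigma_0$ is pure of weight $0$.
\end{proof}

\subsection{}
\begin{proof}[Proof of Theorem A]
Choose $N$ so that $\Pi$ has a nonzero $K_N$-fixed vector $f$, and extend $f$ by zero to $Y(\bF_q)/\Xi$. Choose $x$ as in \ref{ss:estimate}. Theorem \ref{ss:main} gives an Arthur parameter $\psi$ such that $\sigma_\psi$ belongs to $f$. Let $z$ lie in the excursion algebra of $W_{F_v}$. Orthogonal projection onto $\Pi$ is $G(F_v)$-equivariant, so Theorem \ref{ss:shtukas} gives
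\[
\langle\overline{zu},f\rangle=z(\mathrm{LLC}^{\mathrm{ss}}(\Pi_v))\langle\overline u,f\rangle\quad\text{for all }u\text{ in }\cC.
\]
Taking $u=u_0$ shows that $\sigma_\psi|_{W_{F_v}}$ and $\mathrm{LLC}^{\mathrm{ss}}(\Pi_v)$ define the same character of the local excursion algebra. This proves the first claim.

If $\sigma$ occurs in V.~Lafforgue's decomposition, choose a cusp form $f$ that is an eigenvector for $\Exc$ with eigenvalue $\sigma$. It is a Hecke eigenvector at $x$. It has compact support modulo $\Xi$, so it equals $\overline u_0$ for some $u_0$ in $\cC$. Thus $\sigma$ belongs to $f$, and Theorem \ref{ss:main} applies.
\end{proof}

\subsection{}
\begin{proof}[Proof of Theorem B]
Let $\Pi$ be discrete, and let $O$ be the nilpotent orbit of the parameter $\psi$ just constructed. The Satake parameter of $\Pi_v$ lies in $A_v(O)$ for all $v$ in $X^{\mathrm{ur}}$. Since the $A_v(O)$ are disjoint, $O$ depends only on $\Pi$. If $\Pi_v$ has a vector fixed by a hyperspecial subgroup $K_v$, then we can choose the model and the level so that $v$ lies in $X^{\mathrm{ur}}$ and $K_N$ has component $K_v$. So the Satake parameter of $\Pi_v$ lies in $A_v(O)$ at every such $v$.

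The same applies to the Levi subgroups $M$ of $G$. By the spectral decomposition \cite[VI.2]{MW95}, the space $L^2(G(F)\Xi\backslash G(\bA_F))$ is a Hilbert sum of subrepresentations of the following kind. Each embeds in a direct integral of unitary parabolic inductions of $\Pi\otimes\chi$. Here $\Pi$ is a fixed discrete automorphic representation of some $M$, and $\chi$ runs over unitary characters of $M(\bA_F)/M(\bA_F)^1$. After twisting, we may assume that the central character of $\Pi$ is trivial on a lattice, so that Theorem A applies to $\Pi$.

Let $O$ be the $\widehat G$-orbit containing the nilpotent orbit of $\Pi$. The Satake parameters of all these inductions lie in the compact set $A_v(O)$. Grouping the summands according to $O$ gives the decomposition. It is unique because the $A_v(O)$ are disjoint and every smooth vector is spherical at almost all places.
\end{proof}

Remark (2) of the introduction follows by comparing the hyperbolic parts of the Satake parameters of $\Pi$ and $\tau\otimes\chi$ at one unramified place.

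\end{document}
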